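\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\A}{\mathcal A}
\newcommand{\F}{\mathcal F}
\newcommand{\Sub}{\mathcal S}
\newcommand{\eps}{\varepsilon}
\newcommand{\Hb}{\overline H}
\newcommand{\Zb}{\overline Z}
\newcommand{\one}{\mathbf 1}
\newcommand{\dd}{\mathrm d}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[Correctors in the stationary ergodic setting]{Existence and uniqueness of correctors\\ in the stationary ergodic setting}
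\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a convex stationary ergodic Hamilton--Jacobi equation in the plane, of first order or viscous, has exactly one corrector with stationary increments, up to constants, at every extreme point of a sublevel of the effective Hamiltonian above the minimum. For first order equations in the plane we characterize all the momenta outside the flat part that admit a corrector, and we show that the random Aubry set is a uniqueness set. No independence or mixing is assumed. These results fail in every dimension $N\geq3$, where we construct a smooth Tonelli Hamiltonian that has no corrector for any nonzero momentum.
\end{abstract}
\maketitle

\section{Introduction}

The subject of this paper is the cell problem
\begin{equation}\label{cell}
-\tr\big(A(x,\omega)D^2u\big)+H(x,P+Du,\omega)=\Hb(P)\qquad\text{in }\R^N,
\end{equation}
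with coefficients that are stationary for an ergodic action of $\R^N$ on a probability space $\Omega$. The Hamiltonian is convex and superlinear in the momentum, the matrix $A\geq0$ may be degenerate or zero, and $\Hb$ is the effective Hamiltonian. A \emph{corrector} is a Lipschitz random solution that is sublinear at infinity and has stationary increments. In periodic media correctors exist for all $P$ \cite{LPV}. In random media Lions and Souganidis \cite{LS03} showed that they may fail to exist. It has since been a basic problem to decide when they do, and what determines them.

For $A=0$, Davini and Siconolfi settled the one--dimensional case \cite{DS09} and began a stochastic weak KAM theory in higher dimension \cite{DS11,DS12,DS16}. They defined a random Aubry set, which produces correctors through a Lax formula when it is nonempty, and they constructed subsolutions that are strict outside it. Two questions remained, see \cite[Section 6]{DS12} and the introduction of \cite{DS16}. Does the existence of a corrector force the Aubry set to be nonempty? Is a corrector determined by its trace on the Aubry set, as in the periodic case?

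The most general existence result is due to Cardaliaguet and Souganidis \cite{CS17}, who built on an idea of Damron and Hanson \cite{DH14}; see \cite{GJR} for lattice models. It provides sublinear solutions when $P$ is an extreme point of a sublevel of $\Hb$. These solutions are constructed on an enlarged probability space. Whether they can be chosen with stationary increments on $\Omega$ is left open in \cite{CS17}, where a negative answer is expected in general.

More is known for planar models with some independence. Existence and uniqueness of the analogous objects were proved by Bakhtin, Cator and Khanin \cite{BCK} for Poissonian forcing, by Ahlberg and Hoffman \cite{AH} for first passage percolation with unique geodesics and finite energy, and by Janjigian, Rassoul-Agha and Sepp\"al\"ainen \cite{JRS} for the corner growth model. These works rely on the coalescence of geodesics, which already fails in a homogeneous medium. At the opposite end, periodic planar media are the subject of Aubry--Mather theory \cite{Ba88}.

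Our results concern arbitrary stationary ergodic media and momenta outside the flat part, that is with $\Hb(P)>\min\Hb$. The answers turn out to depend on the dimension.

First, let $N=2$ and let $P$ be an extreme point of its sublevel. We prove that a corrector exists on $\Omega$ and is unique up to an additive constant, both for first order and for viscous equations, see Theorem \ref{thm extremal}. The whole family of discounted approximations converges to it and, in the Tonelli case, so does the Lax--Oleinik semigroup. These are random counterparts of the convergence theorems of \cite{DFIZ,Fa98}.

Secondly, for $N=2$ and $A=0$ we complete the picture. A corrector exists if and only if $P$ is an extreme point or the Aubry set is nonempty. If the Aubry set is nonempty it is a uniqueness set, and if it is empty the corrector is unique up to a constant, see Theorem \ref{thm plane}. The argument for nonextreme points works in any dimension on faces of codimension one. Two short examples then show that a corrector can coexist with an empty Aubry set when $N=2$, and that a nonempty Aubry set need not be a uniqueness set when $N=3$. This answers both questions above.

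Thirdly, for every $N\geq3$ we construct a smooth stationary function $n$, bounded between positive constants, such that $|Du|=n(x,\omega)$ has no solution with stationary increments, see Theorem \ref{thm none}. Hence the Tonelli Hamiltonian $|p|^2/n^2$ has no corrector for \emph{any} $P\neq0$. This confirms the expectation of \cite{CS17} in a strong form, in exactly the dimensions where a convex example of this kind is possible.

Coalescence is replaced by the following observation. If two correctors in the plane do not differ by a constant, their difference has a positive density of long ridges, separated by valleys. By switching from one corrector to the other along the ridges we obtain subsolutions whose slopes lie on both sides of $P$, so $P$ is not extreme. Existence is then deduced from uniqueness, in the manner of Yamada and Watanabe \cite{YW}; see \cite{JRS} for this point of view on Busemann functions. The study of faces rests on a volume count in the spirit of \cite{BK}. The last construction combines the disjoint tubes of Hedlund \cite{He} with a hierarchy of highways, as in \cite{HM,AB}. Its main feature is that there are two interlaced systems of highways, between which every solution must choose, while no stationary rule can tell them apart.

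We do not treat the flat part of $\Hb$, nor nonextreme momenta for viscous equations.

Section \ref{sec basic} collects the assumptions and the known facts we use. Section \ref{sec extremal} is about extreme points in the plane, Section \ref{sec aubry} about the Aubry set, and Section \ref{sec none} contains the construction for $N\geq3$.

\section{Basic material}\label{sec basic}

\subsection{Stationary ergodic setting}
We write $B_r(x)$ for closed balls, $B_r=B_r(0)$, $|\cdot|_1$ and $|\cdot|_\infty$ for the $\ell^1$ and $\ell^\infty$ norms, and $\one=(1,\dots,1)$. Inequalities between vectors are meant componentwise.

Let $(\Omega,\F,\PP)$ be a complete probability space with $L^2(\Omega)$ separable. Let $(\tau_z)_{z\in\R^N}$ be a jointly measurable, measure preserving and ergodic action on it. A \emph{Lipschitz random function} is a random variable with values in $C(\R^N)$, endowed with local uniform convergence, whose realizations share a Lipschitz constant. Such a function $u$ is \emph{stationary} if $u(\cdot+z,\omega)=u(\cdot,\tau_z\omega)$ a.s. for every $z$. It has \emph{stationary increments} if this holds up to a random additive constant.

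When $u$ has stationary increments, the ergodic theorem gives a bounded random vector $\xi$ such that
\begin{equation}\label{slope}
u(x)=\langle\xi,x\rangle+o(|x|)\quad\text{a.s.},\qquad \langle\EE\xi,x\rangle=\EE\big(u(x)-u(0)\big).
\end{equation}
This does not need ergodicity, see \cite[Section 3]{CS17}. For an ergodic action $\xi$ is constant. We call $u$ \emph{admissible} if it has stationary increments and is a.s. sublinear.

An \emph{extension} of $\Omega$ is a probability space with a measure preserving action of $\R^N$, not necessarily ergodic, and a measure preserving equivariant map to $\Omega$.

\subsection{Stochastic Hamilton--Jacobi equations}
As in \cite{DS16}, we always assume:
\begin{itemize}
\item[(H1)] $\omega\mapsto H(\cdot,\cdot,\omega)\in C(\R^N\times\R^N)$ is measurable;
\item[(H2)] $H$ is convex in $p$;
\item[(H3)] $H(x,p,\omega)$ lies between two superlinear functions of $|p|$;
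\item[(H4)] $H(\cdot+z,\cdot,\omega)=H(\cdot,\cdot,\tau_z\omega)$ for all $z$ and $\omega$.
\end{itemize}
Nothing else is required when $A=0$. Otherwise we make the usual assumptions of the viscous theory \cite{AT14,AT15}: $A=\Sigma\Sigma^T$, with $\Sigma$ stationary, bounded and Lipschitz in $x$ uniformly in $\omega$, and for some $m>1$ and $C>0$
\[
C^{-1}|p|^m-C\leq H\leq C(|p|^m+1),\qquad |D_xH|\leq C(|p|^m+1).
\]
We call $H$ \emph{Tonelli} if it is $C^2$ in $(x,p)$ and if, on each set $\R^N\times B_R\times\Omega$, its first and second derivatives are bounded and $D_p^2H$ is uniformly positive definite.

A sub-- or supersolution \emph{at level $a$} is a Lipschitz viscosity sub-- or supersolution of
\[
-\tr(AD^2u)+H(x,Du,\omega)=a.
\]
We use the following standard facts, see \cite{CIL,AT15}.
\begin{itemize}
\item[(F1)] If $u_i$ are subsolutions at levels $a_i$, a convex combination $\sum\pi_iu_i$ is a subsolution at level $\sum\pi_ia_i$.
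\item[(F2)] If, in an open set, $u$ is a subsolution at level $a$ and $v$ is a supersolution at level $b>a$, then $u-v$ has no local maximum there.
\item[(F3)] Adding a smooth $\varphi$ with $|D\varphi|+|D^2\varphi|\leq\eps\leq1$ to a $\kappa$--Lipschitz sub-- or supersolution changes its level by at most $C(\kappa)\eps$.
\end{itemize}

Let $\Hb(P)$ be the infimum of the levels at which there is a subsolution of the form $\langle P,x\rangle+g(x,\omega)$, with $g$ admissible. For $\lambda>0$ let $v_\lambda^P$ be the bounded Lipschitz solution of
\[
\lambda v-\tr(AD^2v)+H(x,P+Dv,\omega)=0\qquad\text{in }\R^N.
\]
It is stationary. Both $\lambda v_\lambda^P$ and $Dv_\lambda^P$ are bounded, uniformly for $\lambda\leq1$ and $P$ bounded.

\begin{theorem}[\cite{LS03,LS10,DS11,CS17}]\label{known}
The infimum defining $\Hb(P)$ is attained, $\Hb$ is convex and superlinear, and $\lambda v^P_\lambda(0,\cdot)\to-\Hb(P)$ in probability as $\lambda\to0$. No constant other than $\Hb(P)$ in \eqref{cell} allows an admissible solution.
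\end{theorem}

The proof of the convergence in \cite{LS10} needs no uniform continuity of $H$ in $x$. Indeed, if $\langle P,x\rangle+g$ is a subsolution at level $a$ as above, looking at a maximum point of $g-\eps\sqrt{1+|x|^2}-v_\lambda^P$ gives $\liminf\lambda v_\lambda^P(0)\geq-a$ a.s. Conversely, if $\EE(\lambda v_\lambda^P(0))\to-a$ along a sequence, a weak limit of $v_\lambda^P-v_\lambda^P(0)$ provides such a $g$. The function $\Hb$ is the effective Hamiltonian of \cite{RT,So99,AT14}.

\begin{definition}
A \emph{corrector} for $P$ is an admissible almost sure solution of \eqref{cell}. Assume $\Hb(P)>\min\Hb$, so that $P$ lies on the boundary of the convex body $\Zb=\{\Hb\leq\Hb(P)\}$. We call $P$ \emph{extremal} if it is an extreme point of $\Zb$, and \emph{facial} if it lies in the relative interior of an $(N-1)$--dimensional face of $\Zb$.
\end{definition}

In the plane, every $P$ outside the flat part is either extremal or facial. When $P$ is fixed we \emph{normalize} by replacing $H$ with $H(x,P+p,\omega)-\Hb(P)$. Then $P=0$ and $\Hb(0)=0$.

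We shall need the following form of the perturbed test function method \cite{Ev}.

\begin{lemma}\label{blow}
Every sequence $R_n\to\infty$ has a subsequence along which the following holds for a.e. $\omega$. If $\Pi$ is a closed box and $U_n$ are equi--Lipschitz subsolutions at level $0$ in the interior of $R_n\Pi$, then any uniform limit point $\overline U$ of $R_n^{-1}U_n(R_n\,\cdot)$ satisfies $\Hb(D\overline U)\leq0$ a.e. in $\Pi$.
\end{lemma}

\begin{proof}
The functions $R_n^{-1}v^Q_{1/R_n}(R_n\,\cdot)$ are equi--Lipschitz and, by stationarity, converge in probability to $-\Hb(Q)$ at every point. Along a subsequence they converge locally uniformly, a.s., for all rational $Q$.

Suppose that $\Hb(D\overline U(x_0))>0$ at an interior point of differentiability. Take $\eps$ small and a rational $Q$ with $|Q-D\overline U(x_0)|<\eps$. By (F3), for large $n$ the function
\[
\varphi_n(y)=\langle Q,y\rangle+v^Q_{1/R_n}(y)+\eps\sqrt{1+|y-R_nx_0|^2}
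\]
is a supersolution at a positive level in $R_n\Pi$. After rescaling, $U_n-\varphi_n$ accumulates at $\overline U(x)-\langle Q,x\rangle-\eps|x-x_0|+\Hb(Q)$, which has a strict local maximum at $x_0$. This contradicts (F2).
\end{proof}

\subsection{Rays and the random Aubry set}\label{sec rays}
Here $A=0$ and $H$ is normalized. Let $L$ be the Lagrangian and $h_t(y,x)$ the least action of a curve going from $y$ to $x$ in time $t$. Set
\[
T_tg(x)=\inf_y\big(g(y)+h_t(y,x)\big),\qquad S(y,x)=\inf_{t>0}h_t(y,x).
\]
A subsolution $g$ at level $a$ satisfies $g(x)-g(y)\leq h_t(y,x)+at$. The solutions at level $0$ are the fixed points of $(T_t)_{t>0}$.

If $u$ is such a solution, by concatenating minimizers we get from every $x$ a \emph{ray} of $u$. This is a curve $\gamma:[0,\infty)\to\R^N$ with $\gamma(0)=x$ such that, for each $t$, the action of $\gamma|_{[0,t]}$ run backwards is
\[
h_t(\gamma(t),x)=u(x)-u(\gamma(t)).
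\]
One has $|\gamma(t)-x|\leq Ct$. For any subsolution $g$ at level $-a$,
\begin{equation}\label{mono}
(g-u)(\gamma(t))\geq(g-u)(x)+at.
\end{equation}

Let $\Sub$ be the class of admissible subsolutions at level $0$. The \emph{random Aubry set} $\A(\omega)$ is a stationary closed random set, so it is either a.s. empty or a.s. nonempty. We only need the following properties.

\begin{theorem}[{\cite[Section 3]{DS16}}]\label{DS}
\
\begin{itemize}
\item[(i)] If $\A\neq\emptyset$ and $v\in\Sub$, the Lax extension $\overline v(x)=\inf_{y\in\A}\big(v(y)+S(y,x)\big)$ is a corrector. It satisfies $\overline v\geq v$, with equality on $\A$.
\item[(ii)] If $v\in\Sub$, then a.s. $T_tv=v$ on $\A$ for all $t>0$.
\item[(iii)] There is $w_*\in\Sub$ such that a.s. $T_tw_*>w_*$ outside $\A$ for all $t>0$.
\end{itemize}
\end{theorem}

\section{Extremal momenta in the plane}\label{sec extremal}

In this section $N=2$ and the equation may be viscous. In the first subsection we prove uniqueness on any extension of $\Omega$. In the second we deduce existence and convergence. The result is the following.

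\begin{theorem}\label{thm extremal}
Let $N=2$ and let $P$ be extremal. Then there is a corrector $u_P$ for $P$ with $u_P(0,\cdot)=0$, and every corrector for $P$ a.s. differs from it by a constant. Moreover, $v_\lambda^P-v_\lambda^P(0)\to u_P$ in probability in $C(\R^2)$ as $\lambda\to0$.
\end{theorem}

Every level of $\Hb$ above the minimum contains extremal points. If the law of the medium is invariant under rotations, all momenta outside the flat part are extremal.

\subsection{Uniqueness}
We normalize $H$. The open set $\{\Hb<0\}$ is nonempty and does not contain $0$. After a rotation it contains the two points $-r(1,\pm2\beta)$, for some $r,\beta>0$. Hence there are $a>0$ and subsolutions $g_1,g_2$ at level $-a$ such that, a.s.,
\begin{equation}\label{g12}
\min\{g_1,g_2\}(y)=-r\,(y_1+2\beta|y_2|)+o(|y|).
\end{equation}
Consider the open cones $C_K=\{y:\ y_1+\beta|y_2|<K\}$. The next lemma is deterministic and serves as a substitute for characteristics.

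\begin{lemma}\label{escape}
Let $u,v$ be sublinear solutions at level $0$, and let $(u-v)(x)>s$. Then, for all large $K$, the connected component of $x$ in $\{u-v>s\}\cap C_K$ is unbounded.
\end{lemma}

\begin{proof}
Put $u_0=u$ and $u_i=g_i+M$ for $i=1,2$, and let $\kappa$ be a common Lipschitz constant. For a small $\theta>0$ set
\[
U=\Phi(u_0,u_1,u_2),\qquad \Phi(r_0,r_1,r_2)=-\frac1\theta\log\sum_ie^{-\theta r_i}.
\]
Then $U\leq\min_iu_i$, and $U(x)\to u(x)$ as $M\to\infty$. Fix $M$ with $(U-v)(x)>s$. By \eqref{g12} and the sublinearity of $v$,
\[
\{U-v>s\}\subset\{u-v>s\}\cap C_K\qquad\text{for large }K.
\]
So it suffices to show that $U-v$ has no local maximum.

Suppose it has one at $x_0$. The partial derivatives $\pi_i$ of $\Phi$ at $(u_i(x_0))_i$ are positive and add up to $1$, and
\[
D^2\Phi[h,h]=-\theta\Big(\sum\pi_ih_i^2-\big(\sum\pi_ih_i\big)^2\Big)\geq-\theta\sum_{i=1,2}\pi_i(h_i-h_0)^2.
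\]
Define
\[
\widetilde U(y)=\sum_i\pi_iu_i(y)-3\theta\kappa^2(1-\pi_0)|y-x_0|^2.
\]
By Taylor's formula $U-\widetilde U$ has a local minimum at $x_0$, so $\widetilde U-v$ has a local maximum there. By (F1) and (F3), $\widetilde U$ is a subsolution near $x_0$ at level $(1-\pi_0)(C\theta-a)$, where $C$ does not depend on $\theta$, $M$ or $x_0$. For $\theta<a/C$ this contradicts (F2).
\end{proof}

\begin{prop}\label{unique}
Let $0$ be extremal, and let $u,v$ be admissible solutions at level $0$ defined on an extension of $\Omega$. Then $u-v$ is a.s. constant.
\end{prop}

\begin{proof}
Set $w=u-v$, with $w(0)=0$, and suppose that $w$ is nonconstant with positive probability.

\smallskip
\emph{Step 1: a ridge between two valleys.} Given $K>0$, we say that there is a \emph{ridge above $s$ at position $t$} if the open set
\[
\{w>s\}\cap(te_2+C_K)
\]
has an unbounded component that meets $\{y_1>0\}$. A \emph{valley below $s$} is defined in the same way with $\{w<s\}$. These conditions are measurable, since they can be tested on polygonal paths with rational vertices.

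By stationarity, $w$ is nonconstant on $\{y_1>0\}$ with positive probability. We apply Lemma \ref{escape} to $u-v$ and to $v-u$. We find deterministic $\delta,K,C>0$ and an event $E_0$ of positive probability on which, for some $s\in[-C,C]$, there are a valley below $s$ and a ridge above $s+2\delta$ at position $0$.

Let $M_0=2K/\beta$. The cones $te_2+C_K$, $t\in M_0\N$, have disjoint traces on $\{y_1=0\}$. If $\tau_{te_2}\omega\in E_0$, there is $s_t\in\delta\Z$ at bounded distance from $w(te_2)$ such that there are a valley below $s_t$ and a ridge above $s_t+\delta$ at position $t$. By Birkhoff's theorem, with positive probability these $t$ have positive density in $M_0\N$. Since $w$ is sublinear, $s_t$ takes only $o(T)$ values for $t\leq T$. So some value is taken three times.

Consequently there are deterministic $t_1<t_2<t_3$ in $M_0\N$ and an event $E$ of positive probability on which, for some $s$, there are valleys below $s$ at $t_1$ and $t_3$, and a ridge above $s+\delta$ at $t_2$.

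\smallskip
\emph{Step 2: many separated ridges.} Let $M=t_3+M_0$, $R_n=nM$ and
\[
J_n=\{0\leq j<n:\ \tau_{jMe_2}\omega\in E\}.
\]
Fix $\omega$ such that $\#J_n/n\to\eta>0$, the functions $u,v$ are sublinear solutions, and the conclusion of Lemma \ref{blow} holds along a subsequence. Let
\[
\Pi=[-1,0]\times[-2-1/\beta,\,2+1/\beta].
\]
A \emph{crossing} is a simple polygonal arc in $R_n\Pi$ that joins the right side to the left side and meets the boundary only at its endpoints, which are not corners. It separates the rectangle into a lower and an upper part.

A ridge or a valley at a position $t\in[0,R_n]$ contains a crossing that starts at distance less than $K/\beta$ from $te_2$, because its cone misses the horizontal sides of $R_n\Pi$. For $j\in J_n$ we thus obtain a number $s_j$ and crossings $\alpha_j,\gamma_j,\alpha_j'$ such that
\[
w<s_j\ \text{ on }\alpha_j\cup\alpha_j',\qquad w>s_j+\delta\ \text{ on }\gamma_j.
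\]
Going up the right side, their starting points occur in the order $\alpha_j,\gamma_j,\alpha'_j$, and these triples are ordered according to $j$.

Let $O_j$ be the component of $\{w>s_j\}\cap R_n\Pi$ that contains $\gamma_j$. The sets $O_j$ are pairwise disjoint. Indeed, suppose $O_i\cap O_j\neq\emptyset$ with $i\neq j$ and $s_i\leq s_j$. Then $O_j\subset O_i$, so $O_i$ contains the starting points of $\gamma_i$ and $\gamma_j$. These are separated by $\alpha_i$ or by $\alpha_i'$, and neither arc meets $O_i$.

\smallskip
\emph{Step 3: two new subsolutions.} Let $f_j=w-s_j$ on $O_j$ and $f_j=0$ on the rest of $R_n\Pi$. Let $\chi_j$ be the indicator function of the part of $R_n\Pi$ above $\gamma_j$. Define
\[
U_n^+=v+\sum_{j\in J_n}\max\{f_j,\ \delta\chi_j\},\qquad
U_n^-=v+\sum_{j\in J_n}\max\{f_j-\delta,\ -\delta\chi_j\}.
\]
Near $\gamma_j$, where $\chi_j$ jumps, we have $f_j>\delta$. Hence each summand is Lipschitz, and its gradient vanishes a.e. outside $O_j$. It follows that $|D(U_n^\pm-v)|\leq|Dw|$ a.e., so the functions $U^\pm_n$ are equi--Lipschitz.

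They are subsolutions at level $0$ in the interior of $R_n\Pi$. In $O_j$, all summands but the $j$--th are locally constant, so $U_n^\pm$ is locally of the form $u+c$ or $\max\{u+c,v+c'\}$. At a point outside $\bigcup_jO_j$, the function $U_n^\pm-v$ has a local minimum. Hence a test function that touches $U_n^\pm$ from above at that point also touches $v$ from above, up to a constant.

At each point at most one $f_j$ is nonzero, and it is bounded by the oscillation of $w$ on $R_n\Pi$. Therefore
\[
U_n^\pm=\pm\,\delta\sum_{j\in J_n}\chi_j+o(R_n)\qquad\text{uniformly in }R_n\Pi.
\]
Along a further subsequence, $R_n^{-1}U^\pm_n(R_n\,\cdot)\to\pm\overline U$, where $\overline U$ is Lipschitz, equal to $0$ on the bottom side of $\Pi$ and to $\delta\eta/M>0$ on the top side. By Lemma \ref{blow}, both $D\overline U$ and $-D\overline U$ belong to $\Zb$ a.e. Since $0$ is an extreme point of $\Zb$, we get $D\overline U=0$ a.e., a contradiction.
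\end{proof}

\subsection{Existence and convergence}

\begin{prop}\label{conv}
Let $0$ be extremal. Let $u_n$ be admissible $\kappa$--Lipschitz random functions on $\Omega$ with $u_n(0)=0$. Assume that for every $R$ there are random variables $\eps_{n,R}\to0$ in probability such that, in $\{|x|<R\}$, $u_n$ is a subsolution at level $\eps_{n,R}$ and a supersolution at level $-\eps_{n,R}$. Then $u_n$ converges in probability to a corrector.
\end{prop}

\begin{proof}
By Proposition \ref{unique} there is at most one corrector vanishing at $0$. So it is enough to extract from any subsequence a further one that converges to a corrector. We may thus assume that $\eps_{n,R}\to0$ a.s. for all $R\in\N$.

Let $\mathcal K$ be the compact metric space of $\kappa$--Lipschitz functions vanishing at $0$, with the action $\vartheta_zf=f(\cdot+z)-f(z)$. By compactness of Young measures \cite{Va}, along a subsequence there is a measurable family of probability measures $\mu_\omega$ on $\mathcal K$ such that
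\begin{equation}\label{young}
\EE\,G(\omega,u_n)\to\EE\int_{\mathcal K}G(\omega,f)\,\mu_\omega(\dd f)
\end{equation}
for every bounded $G$ that is measurable in $\omega$ and continuous in $f$.

Take for $G$ the distance from $f$ to $\{u_n(\cdot,\omega):n\geq m\}$. We see that $\mu_\omega$ is concentrated on limit points of the sequence, which are solutions at level $0$ by stability. Since the $u_n$ have stationary increments, \eqref{young} also gives $\mu_{\tau_z\omega}=(\vartheta_z)_\#\mu_\omega$ a.s., for every $z$. Thus $\Omega\times\mathcal K\times\mathcal K$, with the measure $\PP(\dd\omega)\,\mu_\omega(\dd u)\,\mu_\omega(\dd v)$, is an extension of $\Omega$. On it, the coordinates $u$ and $v$ are solutions with stationary increments.

To see that they are sublinear we argue as in \cite{CS17}. The slope $\xi$ of $u$ in \eqref{slope} has mean zero, by \eqref{young} with $G=f(x)$. It belongs to $\Zb$ a.s., by Lemma \ref{blow}. Since $0$ is an extreme point, $\xi=0$ a.s. The same holds for $v$.

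Proposition \ref{unique} now gives $u=v$ a.s. This means that $\mu_\omega$ is a Dirac mass, say at $u_*(\cdot,\omega)$, and $u_*$ is a corrector on $\Omega$. Taking for $G$ the distance from $f$ to $u_*(\cdot,\omega)$, we obtain convergence in probability.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm extremal}]
By Theorem \ref{known} and the uniform Lipschitz bound, Proposition \ref{conv} applies to $v^P_{\lambda_n}-v^P_{\lambda_n}(0)$ for every sequence $\lambda_n\to0$. Uniqueness is Proposition \ref{unique}.
\end{proof}

\begin{cor}\label{large time}
Let $N=2$, $A=0$, $H$ be Tonelli and $P$ be extremal. Let $T_t$ be the semigroup of the normalized Hamiltonian. Then for every admissible $g$ we have $T_tg-T_tg(0)\to u_P$ in probability as $t\to\infty$.
\end{cor}

\begin{proof}
The functions $T_tg$ are admissible, equi--Lipschitz and semiconcave, see \cite{DS16}. Since $g$ is sublinear, homogenization \cite{RT,So99} gives $T_tg/t\to0$ locally uniformly, a.s.

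Let $x\in B_R$ be a point of differentiability of $T_tg$. The number $e=H(x,DT_tg(x))$ is the conserved energy of the minimizer for $T_tg(x)$, whose speed is therefore bounded. We reparametrize this curve linearly on $[0,(1+h)t]$, with $|h|\leq1/2$, and get
\[
T_{(1+h)t}\,g(x)\leq T_tg(x)-het+Ch^2t.
\]
Using both signs of $h$, we find $|e|\leq C|h|+o(1)/|h|$ as $t\to\infty$, uniformly in $x\in B_R$. So $e\to0$ uniformly. By convexity of $H$ and semiconcavity of $T_tg$, the bounds on $e$ hold in the viscosity sense, and Proposition \ref{conv} applies.
\end{proof}

\section{Correctors and the Aubry set}\label{sec aubry}

In this section $A=0$, and $\A$, $S$, $\Sub$ refer to the Hamiltonian normalized at $P$. The first subsection contains the existence criterion and the comparison principle. The second shows by two examples how far they can go.

\subsection{Existence criterion and comparison principle}

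\begin{theorem}\label{thm plane}
Let $N=2$ and $\Hb(P)>\min\Hb$.
\begin{itemize}
\item[(i)] A corrector for $P$ exists if and only if $P$ is extremal or $\A\neq\emptyset$.
\item[(ii)] If $\A\neq\emptyset$, every corrector $u$ satisfies a.s.
\begin{equation}\label{lax}
u(x)=\inf_{y\in\A}\big(u(y)+S(y,x)\big)\qquad\text{for all }x.
\end{equation}
In particular, any subsolution at level $0$ that lies below $u$ on $\A$ lies below $u$ everywhere, and two correctors that agree on $\A$ coincide.
\item[(iii)] If $\A=\emptyset$, any two correctors a.s. differ by a constant.
\end{itemize}
\end{theorem}

In view of Theorem \ref{thm extremal}, what remains is the facial case. We treat it in any dimension.

\begin{theorem}\label{thm facial}
Let $N\geq2$ and let $P$ be facial. Then a corrector exists if and only if $\A\neq\emptyset$, and every corrector satisfies \eqref{lax}.
\end{theorem}

Both assertions come from the next proposition.

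\begin{prop}\label{meet}
Let $0$ be facial, let $u$ be a corrector, and let $v\in\Sub$ be such that $v-u$ is stationary. If $X=\{v\geq u\}$ is a.s. nonempty, then it a.s. meets $\A$.
\end{prop}

\begin{proof}
After a rotation, the face lies in $\{p_1=0\}$ and $\Zb\subset\{p_1\leq0\}$. For small $r>0$ the point $-re_1$ is interior to $\Zb$, so $\Hb(-re_1)<0$. Thus there is a subsolution $g(y)=-ry_1+o(|y|)$ at a negative level. By \eqref{mono} and the bound $|\gamma(t)-x|\leq Ct$, the first coordinate tends to $-\infty$ along every ray of $u$. Again by \eqref{mono}, rays that start in $X$ stay in $X$.

Choose $\eta_1,\dots,\eta_N$ in the face, spanning $\{p_1=0\}$ and with $\sum\eta_i=0$. Let $g_i$ be subsolutions at level $0$ such that $g_i-\langle\eta_i,\cdot\rangle$ is admissible. With $w_*$ as in Theorem \ref{DS}, define $W:\R^N\to\R^N$ by
\[
W_i=g_i+w_*-2u.
\]
This map has stationary increments, and
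\[
W(y)=\Lambda y+o(|y|),\qquad(\Lambda y)_i=\langle\eta_i,y\rangle.
\]
The linear map $\Lambda$ has rank $N-1$. Moreover $\min_iW_i(y)\to-\infty$ as $y$ goes to infinity in a hyperplane $\{y_1=k\}$.

If $\gamma$ is a ray from $x$, then $W(\gamma(t))\geq W(x)$ by \eqref{mono}. If $x\notin\A$ and $t>0$, the inequality is strict in every component, because
\[
w_*(x)<T_tw_*(x)\leq w_*(\gamma(t))+u(x)-u(\gamma(t)).
\]

Given $\delta>0$, call $y\in X$ a \emph{$\delta$--record} if $y_1\in\Z$ and there is no $x\in X$ with
\[
x_1\geq y_1+1\qquad\text{and}\qquad W(x)\geq W(y)-\delta\one.
\]
We claim that a.s. there are no records. Otherwise, by stationarity, there are $\delta,M>0$ such that the following event $E$ has positive probability: some $\delta$--record $y\in B_M$ has $y_1=0$, and $|W(y')-W(y)|_\infty>\delta$ whenever $y'_1=0$ and $|y'-y|\geq M$.

For each $z\in\Z\times3M\Z^{N-1}$ with $\tau_z\omega\in E$, choose a corresponding record $y^z\in B_M(z)$ and consider the cube $W(y^z)-[0,\delta]^N$. These cubes are pairwise disjoint. For two sites with the same first coordinate this follows from the last condition in $E$, and for the others from the definition of record. The cubes with $|z|\leq R$ lie within distance $o(R)$ of the $(N-1)$--dimensional set $\Lambda B_R$. So their number is a.s. $o(R^N)$. Taking expectations, we get $\PP(E)=0$, and the claim follows.

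Now choose $k\in\Z$ such that $X$ contains a point $x^0$ with $x^0_1=k+1$; this is possible by following a ray. Let $x$ maximize $\sum_iW_i$ on the compact set
\[
\{x'\in X:\ x'_1=k+1,\ W(x')\geq W(x^0)\}.
\]
Suppose $x\notin\A$. A ray from $x$ reaches a point $y\in X$ with $y_1=k$ and $W(y)\geq W(x)+2\delta\one$, for some $\delta>0$. Since $y$ is not a $\delta$--record, there is $x'\in X$ with $x'_1\geq k+1$ and $W(x')\geq W(x)+\delta\one$. Moving $x'$ along a ray, we may assume $x'_1=k+1$. This contradicts the choice of $x$. Hence $x\in X\cap\A$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm facial}]
If $\A\neq\emptyset$, a corrector exists by Theorem \ref{DS}. Conversely, if $u$ is a corrector, Proposition \ref{meet} with $v=u$ gives $\A\neq\emptyset$.

Let then $\overline u$ be the Lax extension of $u$. The function
\[
(\overline u-u)(x)=\inf_{y\in\A}\big(u(y)-u(x)+S(y,x)\big)
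\]
is stationary and nonnegative, and it vanishes on $\A$. For $\eps>0$ the stationary closed set $\{\overline u-\eps\geq u\}$ does not meet $\A$. By ergodicity and Proposition \ref{meet} it is a.s. empty. Thus $\overline u=u$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm plane}]
If $P$ is facial, all the assertions follow from Theorem \ref{thm facial}. If $P$ is extremal, (i) and (iii) follow from Theorem \ref{thm extremal}. As for (ii), $u$ and its Lax extension are correctors, so they differ by a constant, and they agree on $\A$.
\end{proof}

\subsection{Two examples}
In both examples $H=\frac12|p|^2-V(x,\omega)$ and $P=e_1$, with $V\geq0$ smooth and bounded with all its derivatives. Let $T_t$ be the semigroup of $H(x,e_1+p,\omega)-\frac12$, whose Lagrangian is $\frac12|q-e_1|^2+V$.

The functions $T_t0$ are stationary, equi--Lipschitz and nondecreasing in $t$, and they are positive wherever $V$ is. If their limit is finite, it is a stationary solution. In that case it is a corrector, and $\Hb(e_1)=\frac12>0\geq\min\Hb$.

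\begin{example}[A corrector with empty Aubry set, $N=2$]\label{ex1}
Let $\theta_k=\pi^{-2k}$ and $\Omega=\prod_{k\geq1}\R/2^k\Z$, with Haar measure and the action
\[
(\tau_x\omega)_k=\omega_k+x_2-\theta_kx_1.
\]
It is ergodic because the $\theta_k$ are rationally independent. Let $V$ be the convolution, with a mollifier supported in $B_1$, of
\[
V_0(x,\omega)=\inf\{\theta_k^2:\ \dist((\tau_x\omega)_k,0)\leq2\}.
\]
By the Borel--Cantelli lemma, a.s. only finitely many $k$ contribute on each bounded set, so $V>0$ everywhere. On the other hand, $V\leq\theta_k^2$ on the $k$--th family of lines $\{x:(\tau_x\omega)_k=0\}$.

A curve that moves with velocity $(1,\theta_k)$ on a line of the $k$--th family meets the next family at regular time intervals, of length between $1$ and $2^{k+2}/\theta_k$. We go backwards in time and change family at the second meeting. We obtain a curve defined on $(-\infty,0]$ whose $k$--th piece has action at most $12\cdot2^k\theta_k$, which is summable.

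Hence $u_0=\lim_tT_t0$ is a corrector, and $\inf u_0=0$. Since $T_t0>0$ everywhere, $\A=\emptyset$ by Theorem \ref{DS}(ii).
\end{example}

\begin{example}[The Aubry set is not a uniqueness set, $N=3$]
Let $V$ be as in Example \ref{ex1}. Let $y=x_3+\vartheta$, where $\vartheta$ is an independent uniform phase in $\R/2\pi\Z$. Consider the potential
\[
\sin^2y+V(x_1,x_2,\omega)\sin^2(y/2).
\]
It vanishes exactly on the planes $\{y\in2\pi\Z\}$. So $u=\lim_tT_t0$ is a corrector that vanishes on these planes, and $\A$ is contained in them.

On these planes $w_*(x)-w_*(x-e_1)\leq h_1(x-e_1,x)=0$. The left side is stationary in $x_1$, and its averages along $e_1$ tend to $0$ by sublinearity. So it vanishes, and $T_1w_*=w_*$ on the planes. By Theorem \ref{DS}(iii), $\A=\{y\in2\pi\Z\}$.

The Lax extension of $0$ is also a corrector that vanishes on $\A$. On the plane $\{y=\pi\}$ it is at least $\int_0^\pi\sqrt2\,\sin y\,\dd y>0$. On the same plane $u\leq u_0$, which has infimum $0$. So the two correctors are different.
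\end{example}

\section{Nonexistence in higher dimension}\label{sec none}

We now show that the existence part of Theorem \ref{thm extremal} can fail at all momenta at once when $N\geq3$. The first subsection describes the medium and the second analyzes the solutions.

\begin{theorem}\label{thm none}
Let $N\geq3$. There are an ergodic action of $\R^N$ and a stationary function $n\geq1$, smooth and bounded with all its derivatives, such that the equation
\begin{equation}\label{eik}
|Du|=n(x,\omega)\qquad\text{in }\R^N
\end{equation}
has no viscosity solution with stationary increments. Consequently the Tonelli Hamiltonian $H=|p|^2/n^2$ has no corrector for any $P\neq0$.
\end{theorem}

The second assertion follows from the first. Indeed $\Hb(P)\geq|P|^2/\sup n^2>0$, and a corrector $u$ would give the solution $(\langle P,x\rangle+u)/\Hb(P)^{1/2}$ of \eqref{eik}.

\subsection{Construction of the medium}
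Below, $c$, $C$ and $C_0$ are positive constants that depend only on $N$. We choose, in this order, a small $\theta>0$, a large $K$, and a large multiple $\ell_0\geq K^2$ of $10N$. We set $\ell_{k+1}=\ell_k^4$.

Let $\Omega$ be the compact group of the sequences $\omega_k\in\R^N/\ell_k\Z^N$ with $\omega_{k+1}\equiv\omega_k$ modulo $\ell_k\Z^N$. The group $\R^N$ acts on it by translation, with dense orbits, hence ergodically for the Haar measure. The cubes of the lattice $\ell_k\Z^N-\omega_k$ are called \emph{$k$--cells}. Each of them is contained in one $(k+1)$--cell.

\smallskip
\emph{Tracks.} A \emph{track} of direction $e_i$ is a line parallel to $e_i$ through a point of $10N\Z^N+10i\one-\omega_0$. Since $N\geq3$, distinct tracks are at distance at least $10$. By means of cutoffs around the tracks we find smooth functions $\psi_j$, with $|\psi_j(x)-x_j|\leq C$, such that
\[
n_*:=\sum_j|D\psi_j|\leq C_0
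\]
and with the following property. Within distance $3$ of a track of direction $e_i$, we have $\psi_i=x_i$ and the other $\psi_j$ are constant. In particular $n_*=1$ there.

\smallskip
\emph{Networks.} Let $k\geq2$. We describe a pattern in the cell $Q=[0,\ell_k]^N$, and carry it to the other $k$--cells by translation. Write
\[
\lambda=\ell_{k-1},\qquad\rho=\ell_{k-2}.
\]
The \emph{core} of $Q$ is $[5\lambda,\ell_k-5\lambda]^N$. Let $V(Q)$ be the set of points of $\lambda\Z^N$ in the core. The \emph{nodes} of $Q$ are the points $z^\pm=z\pm\rho\one$, with $z\in V(Q)$.

If $k\geq3$, the \emph{children} of $Q$ are the $(k-1)$--cells contained in $[\lambda^3,\ell_k-\lambda^3]^N$. We split them into rows of four consecutive cells, and give the cells of each row the four \emph{labels} $(\eps,b)\in\{-1,1\}^2$.

For each sign, the \emph{network} $\Gamma^\pm(Q)$ is the union of the following sets.
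\begin{itemize}
\item[(a)] The balls $B_{\rho/2}(z^\pm)$, for $z\in V(Q)$.
\item[(b)] The segments $[z^\pm,z^\pm+\lambda e_i]+10i\one$, for $z,z+\lambda e_i\in V(Q)$. They lie on tracks.
\item[(c)] One \emph{antenna} at each corner of the core. It prolongs outwards, by a length $\lambda$, the segment of direction $e_1$ in the case of $\Gamma^+$, and the segment of direction $e_2$ in the case of $\Gamma^-$.
\item[(d)] One \emph{wire} for each child $Q'$ and each corner $z$ of $Q'$. Let $(\eps,b)$ be the label of $Q'$. The wire is a polygonal arc that starts in $B_{\rho/2}(z^\pm)$. It ends on the straight prolongation of the antenna of $\Gamma^{\pm\eps}(Q')$ next to $z$, leaving a gap of length
\[
g^\pm=\tfrac12(5\pm b)\,\theta\rho.
\]
We say that this antenna \emph{faces} $z^\pm$.
\end{itemize}

The wires are routed as follows. Take $z$ as the origin and $\rho$ as the unit of length. Up to errors that vanish as $\ell_0\to\infty$, the obstacles near $z$ form a fixed configuration. It consists of the balls $B_{1/2}(\pm\one)$, the lines $\pm\one+\R e_i$ and, for each $\sigma\in\{-1,1\}^N$, the core $\{x:\sigma_ix_i\geq5\text{ for all }i\}$ with the two antennas $[5\sigma,5\sigma-\sigma_ie_i]$, $i=1,2$. Its complement is connected and, as $N\geq3$, it remains connected when finitely many polygonal arcs are removed. So we can join the center of each ball to the prescribed tips by arcs that are pairwise disjoint outside the balls, avoid the other obstacles after leaving their ball, and arrive along the prolongations of the antennas. There are finitely many patterns of labels around $z$, and we fix one choice for each. We then translate each arc slightly, so that it ends at the actual tip, and remove its final piece of length $g^\pm$. In particular all wires have length at most $C\rho$.

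\smallskip
A $k$--cell, $k\geq2$, is \emph{active} if it is a child of the next cell, and so are all the larger cells that contain it. Let $\Gamma(\omega)$ be the union of the networks of the active cells. In an active cell $Q$, a \emph{hub} is a ball together with the wires that start from it. A \emph{link} is a component of what remains of (b) and (c) when the balls are removed. The \emph{body} of a child is the union of its networks and of those of all its descendants.

By construction there is $c>0$ such that, for $\theta<c/10$ and $\ell_0$ large, every active cell $Q$ has the following properties.
\begin{itemize}
\item[(G1)] Each of $\Gamma^\pm(Q)$ is at distance at least $2\theta\rho$ from the rest of $\Gamma$.
\item[(G2)] In the core of $Q$, the set $\Gamma$ consists only of hubs, links and bodies. Links and bodies have diameter at most $N\lambda$, and their mutual distances are at least $c\rho$.
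\item[(G3)] A point in the body of a child $Q'$ is at distance at least $c\rho$ from the hub at $z^\pm$, unless $z$ is a corner of $Q'$ and the point is on the antenna that faces $z^\pm$. In that case the distance is at least $g^\pm$.
\end{itemize}

\smallskip
\emph{The function $n$.} Let $n_0=1$ within distance $2$ of the segments and antennas of $\Gamma$. Let $n_0=C_0$ at the other points within distance $2$ of $\Gamma$, and $n_0=K$ elsewhere. Let $n$ be the convolution of $n_0$ with a mollifier supported in $B_1$. It is stationary and smooth, with bounded derivatives, and $\max\{1,n_*\}\leq n\leq K$. Moreover $n=1$ on segments and antennas, $n\leq C_0$ on $\Gamma$, and $n=K$ at distance more than $3$ from $\Gamma$.

\subsection{Polarization of solutions}
Let $d$ be the distance induced by $n|\dd x|$. We say that a point is \emph{near} a set if it is within distance $3$ of it. If $y$ is near $\Gamma^\pm(Q)$ and $z\in V(Q)$, we can go from $y$ to $z^\pm$ along the network by adjusting one coordinate at a time. This gives
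\begin{equation}\label{upper}
d(y,z^\pm)\leq|y-z|_1+C\rho.
\end{equation}

Fix $\omega$ and any solution $u$ of \eqref{eik}. We have $|u(x)-u(y)|\leq d(x,y)$. By Section \ref{sec rays}, from every $x$ starts an unbounded ray, along which $u$ decreases by $\int n|\dot\gamma|$. The \emph{slow length} of a curve is the Euclidean length of its part that is not near $\Gamma$. If a ray goes from $x$ to $y$ with slow length $l$, then
\begin{equation}\label{lower}
u(x)-u(y)=\int n_*|\dot\gamma|+\int(n-n_*)|\dot\gamma|\geq|x-y|_1-C+(K-C_0)\,l,
\end{equation}
because $\int n_*|\dot\gamma|\geq\sum_j|\psi_j(x)-\psi_j(y)|$.

The first lemma says that rays leave a child through its antennas.

\begin{lemma}\label{exit}
Let $Q'$ be a child of an active cell $Q$, and let $x$ be a node of $Q'$. For each corner $z$ of $Q'$ set
\[
F(z,\pm)=u(z^\pm)+|x-z|_1+Kg^\pm.
\]
Then $u(x)\leq F(z,\pm)+C\rho$ for all corners and both signs. Moreover, for any ray from $x$ there are a corner and a sign such that the ray passes near the antenna of $Q'$ that faces $z^\pm$, and $u(x)\geq F(z,\pm)-C\rho$.
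\end{lemma}

\begin{proof}
Start from $z^\pm$, follow the wire, cross the gap and use \eqref{upper} in $Q'$. If we arrive at the twin node of $x$, we pass to $x$ at a cost $CK\ell_{k-3}\leq\rho$. Thus
\begin{equation}\label{corner}
d(z^\pm,x)\leq|x-z|_1+Kg^\pm+C\rho,
\end{equation}
which proves the first assertion.

For every $\zeta\in V(Q)$ there is a corner $z$ of $Q'$ with $|x-\zeta|_1=|x-z|_1+|z-\zeta|_1$. So \eqref{upper} and \eqref{corner} give
\begin{equation}\label{hub}
d(y,x)\leq|x-y|_1+3K\theta\rho+C\rho\qquad\text{for all $y$ near a hub of }Q.
\end{equation}

A ray from $x$ comes near a hub of $Q$ before leaving $B_{\lambda^2}(x)$, a ball that lies well inside the core of $Q$. Suppose not, and let $y$ be the exit point. The ray then contains at least $\lambda/(3N)$ nonoverlapping arcs of diameter $2N\lambda$. By (G2), each has slow length at least $c\rho-6$. On the other hand $d(x,y)\leq|x-y|_1+CK\lambda$, since $x$ and $y$ are within $C\lambda$ of nodes of $\Gamma^+(Q)$. For $\ell_0$ large this contradicts \eqref{lower}.

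Let then $y$ be the first point of the ray that is near a hub of $Q$, say the hub at $z^\pm$. By \eqref{lower} and \eqref{hub}, the slow length up to $y$ is at most $4\theta\rho<c\rho-6$. Let $y'$ be the last point before $y$ that is near the body of $Q'$. By (G2), between $y'$ and $y$ the ray cannot come near a link or another body. So this arc is entirely slow, and $|y-y'|\leq4\theta\rho$.

By (G3), $z$ is a corner of $Q'$, the point $y'$ is near the antenna that faces $z^\pm$, and the slow length is at least $g^\pm-6$. Finally $|y-z|+|u(y)-u(z^\pm)|\leq C\rho$, so \eqref{lower} gives $u(x)\geq F(z,\pm)-C\rho$.
\end{proof}

For an active cell $Q$ and $z\in V(Q)$, set
\[
s(Q,z)=\frac{u(z^+)-u(z^-)}{K\theta\rho}.
\]
We say that $Q$ is \emph{polarized with sign} $\varsigma\in\{-1,1\}$ if $\varsigma\,s(Q,z)\geq3/2$ for all $z\in V(Q)$. In these units an error $C\rho$ becomes $C/(K\theta)$, which is as small as we wish.

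\begin{lemma}\label{polar}
Let $Q'$ be a child, with label $(\eps,b)$, of an active cell $Q$. Assume that $\varsigma\,(s(Q,z)+b)\geq1/2$ at all corners $z$ of $Q'$. Then $Q'$ is polarized with sign $\eps\varsigma$. In particular, this holds for all the children if $Q$ is polarized with sign $\varsigma$.
\end{lemma}

\begin{proof}
We take $\varsigma=1$, the other case being symmetric. At every corner,
\[
F(z,+)-F(z,-)=K\theta\rho\,(s(Q,z)+b)\geq K\theta\rho/2.
\]
So the sign selected by a ray in Lemma \ref{exit} is always $-$. Thus any ray from a node of $Q'$ passes near $\Gamma^{-\eps}(Q')$.

Let $\zeta\in V(Q')$ and $\rho'=\ell_{k-3}$. Follow a ray from the node $\zeta^{\eps}$ of $Q'$ to a point $y$ near $\Gamma^{-\eps}(Q')$. Its slow length is at least $2\theta\rho'-6$, by (G1). By \eqref{lower}, and by \eqref{upper} applied in $Q'$,
\[
u(\zeta^{\eps})-u(y)\geq|\zeta-y|_1+2K\theta\rho'-C\rho',\qquad u(\zeta^{-\eps})-u(y)\leq|\zeta-y|_1+C\rho'.
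\]
Subtracting, we get $\eps\,s(Q',\zeta)\geq2-C/(K\theta)\geq3/2$.
\end{proof}

\begin{lemma}\label{fifth}
Let $Q$ be an active $k$--cell, with $k\geq3$. For each of the two signs, at least one fifth of the children of $Q$ are polarized with that sign.
\end{lemma}

\begin{proof}
We apply Lemma \ref{exit} to $Q$, as a child of the next cell. We get
\[
|u(z^\pm)-\Phi(z)|\leq C\lambda\quad\text{for }z\in V(Q),\qquad\Phi(z)=\min_\zeta\big(a_\zeta+|z-\zeta|_1\big),
\]
where $\zeta$ runs over the corners of $Q$ and the $a_\zeta$ are constants.

Along a line of $V(Q)$ of direction $e_i$, the function $\Phi$ has the form $\min\{a+z_i,a'-z_i\}$. The function $z\mapsto u(z^\pm+10i\one)$ is $1$--Lipschitz along that line, since $n=1$ on the segments. Their difference is bounded by $C\lambda$ and is monotone on each of two intervals. So its total variation is at most $C\lambda$, and its increment exceeds $\rho$ on at most $C\lambda$ edges of the line. Since $|u(z^\pm+10i\one)-u(z^\pm)|\leq C$, on all but $C\lambda$ edges of the line the increment of $s(Q,\cdot)$ is at most $C/(K\theta)$ in absolute value.

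Each line has about $\lambda^3$ edges. Hence, for all but a fraction $C\lambda^{-2}$ of the rows of four children, $s(Q,\cdot)$ oscillates by at most $1$ on the corners of the four cells. In such a row, either $s\geq-1/2$ at all these corners, or $s\leq1/2$ at all of them. Lemma \ref{polar} applies to the two children with $b=1$ in the first case, and to the two with $b=-1$ in the second. The two children have opposite values of $\eps$, so they are polarized with opposite signs.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm none}]
Suppose that $u$ is a solution of \eqref{eik} with stationary increments. Let $Q_k$ be the $k$--cell that contains the origin, which is a.s. unique. Let $G$ be the event that $Q_2$ is active. Then
\[
\PP(G)\geq1-C\sum_k\ell_k^{-1}>0.
\]
Define a random variable $f$ as the sign of polarization of $Q_2$, if this cell is active and polarized, and as $0$ otherwise.

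Fix $k\geq2$ and $\varsigma\in\{-1,1\}$. Let $\F_k$ be the $\sigma$--algebra generated by $\omega_k$. Any $B\in\F_k$ is invariant under $\tau_z$ for $z\in\ell_k\Z^N$. Polarization depends only on the increments of $u$, so the state of $Q_k$ for $\tau_z\omega$ is a.s. the state of $Q_k+z$ for $\omega$. The active $k$--cells are exactly the children of the active $(k+1)$--cells. Averaging over the points $z\in\ell_k\Z^N$ of a large cube and using Lemma \ref{fifth}, we obtain
\begin{equation}\label{avg}
\PP\big(B\cap\{Q_k\text{ is active and polarized with sign }\varsigma\}\big)\geq\tfrac15\,\PP\big(B\cap\{Q_k\text{ is active}\}\big).
\end{equation}

Let $G_k$ be the event that $Q_i$ is a child of $Q_{i+1}$ for $2\leq i<k$. On it, let $\pi_k$ be the product of the labels $\eps$ of $Q_2,\dots,Q_{k-1}$. Both $G_k$ and $\pi_k$ are $\F_k$--measurable, and $G=G_k\cap\{Q_k\text{ is active}\}$. If $G$ occurs and $Q_k$ is polarized with sign $\varsigma$, then $f=\pi_k\varsigma$ by Lemma \ref{polar}. We apply \eqref{avg} to the two sets $B\cap G_k\cap\{\pi_k=\pm1\}$, with the signs $\pm\varsigma$, and add up:
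\[
\PP(B\cap\{f=\varsigma\})\geq\tfrac15\,\PP(B\cap G).
\]
The $\sigma$--algebras $\F_k$ increase and generate $\F$ up to null sets, so this holds for every $B\in\F$. With $B=\{f\neq\varsigma\}$ it shows that $f=\varsigma$ a.s. on $G$. This cannot be true for both signs.
\end{proof}

\begin{remark}
By \cite{CS17}, the cell problem for this Hamiltonian does have sublinear solutions at the extremal momenta, for almost every $\omega$. What fails is the possibility of choosing one in a stationary way. In particular, for no $P\neq0$ does $v_\lambda^P-v_\lambda^P(0)$ converge in probability, even along a sequence $\lambda\to0$, since the limit would be a corrector.
\end{remark}

\end{document}
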